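\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Values of words that are not powers]{Even permutations of large order are values of every word that is not a power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

We find the asymptotic size of the image of every word map on the alternating groups.
For an element $w$ of the free group $F_d$, let $w(A_n)$ be the set of permutations $w(g_1,\dots,g_d)$ with $g_1,\dots,g_d\in A_n$.
Call $w$ a \emph{non-power} if it is not of the form $v^m$ with $m\ge2$.
A conjecture of Shalev (see the surveys \cite{Sh13,BGK14}) predicts that $w(A_n)=A_n$ for every non-power $w$ and all large~$n$.
We prove that $w(A_n)$ contains every even permutation with a cycle of length at least $C(w)$.
It follows that $|w(A_n)|/|A_n|\to1$, which settles the asymptotic form of the conjecture.
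We do not prove the conjecture in full, since permutations with only short cycles are not covered.

The asymptotic statement was known for special words, such as the commutator~\cite{Ore51} and products of two nontrivial words in disjoint variables~\cite{LS09}.
For an arbitrary word, the strongest earlier results known to us are the bound $|w(A_n)|\ge n^{-c}|A_n|$ with an absolute constant~$c$, proved in~\cite{LS09} as a sharpening of~\cite{Lar04}, and the asymptotic density of $w(A_n)$ in the normalized Hamming metric~\cite{ST21}.

One step of the method has a parallel in~\cite{FMS21}, where polyhedra with only three $2$-cells are encoded by triples of Eulerian cycles in $4$-regular graphs, and new triples are produced by reconnecting the cycles at a vertex.
We take the closed paths that spell given words in a Schreier graph, and reconnect them until one path is left for each word.
(For the words $x_1x_2$ and $x_1x_2^{-1}$, such paths are compatible Eulerian cycles in a $4$-regular graph.)
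Three classical devices are also used: completion of labeled graphs~\cite{St83}, joining of coset diagrams as in the work of Higman and Conder~\cite{Con80}, and the production of a $3$-cycle as a commutator.

Fix a finite alphabet and cyclically reduced non-powers $w_1,\dots,w_s$ such that $w_j$ is not conjugate to $w_k^{\pm1}$ for $j\ne k$.
Until Theorem~\ref{main} we assume that each letter occurs in some~$w_j$, that each letter occurs an even number of times in each $w_j$, and that a certain letter $a$ occurs in all the~$w_j$.
Here occurrences with both exponents $\pm1$ are counted.
Let $m_j$ be the number of occurrences of $a$ in~$w_j$.

By a \emph{graph} we mean a finite directed graph whose edges are labeled by letters, with at most one incoming and at most one outgoing edge of each label at each vertex.
It is \emph{complete} if all these edges are present.
Thus a complete graph $Z$ assigns to each letter a permutation of its $|Z|$ vertices.
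Every graph can be completed by adding edges.
The complete graph with one vertex is the \emph{rose}.

A \emph{position} $i$ of \emph{color} $j$ is a place in the cyclic word $w_j$.
Write $y_i$ for the letter or inverse letter in this place and $i^+$ for the next position.
A \emph{state} is a pair $(v,i)$ consisting of a vertex and a position.
Put $S(v,i)=(vy_i,i^+)$ whenever the required edge exists, and call the closed orbits of $S$ \emph{circuits}.
A circuit of color $j$ traces a closed path spelling $w_j^\ell$, and $\ell$ is its \emph{length}.
In a complete graph the circuits of color $j$ correspond to the cycles of the permutation $w_j$, with the same lengths.
This permutation is even, so
\begin{equation}\label{parity}
\#\{\text{circuits of color $j$ in a complete graph $Z$}\}\equiv|Z|\pmod 2.
\end{equation}

The cyclic shifts of $w_j$ are pairwise distinct, and none of them is a cyclic shift of~$w_j^{-1}$.
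Hence the following holds.
\begin{itemize}
\item[$(*)$] If two trajectories of $S$ of color $j$ run along the same path of $|w_j|$ edges, then they do so in the same direction and through the same states.
\end{itemize}
Since roots in a free group are unique, it also follows that a circle spelling $w_j^\ell$ carries exactly one circuit.

Let $e$ be an edge with label $x$.
For each position $i$ with $y_i=x^{\pm1}$ there is exactly one state $e_i=(v,i)$ from which $S$ moves along $e$.
We call these states the \emph{passages} of~$e$.
To \emph{switch} two distinct edges $e$ and $f$ with the same label is to exchange their terminal vertices.
Checking the cases $y_i=x$ and $y_i=x^{-1}$, we see that a switch replaces $S$ by
\begin{equation}\label{switch}
S\circ\prod_i\,(e_i\ f_i).
\end{equation}
In other words, a trajectory arriving at $e_i$ now continues as it did from $f_i$, and vice versa.

\begin{lemma}\label{base}
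There is a nonempty complete graph $X$ in which all circuits trace simple closed paths, and distinct circuits have distinct sets of edges.
\end{lemma}

\begin{proof}
Complete the disjoint union of circles spelling $w_1,\dots,w_s$, and let $X$ be the Cayley graph of the resulting permutation group.
Then $X$ covers the component containing the $j$th circle, and the covering map can be chosen to send any given vertex to the initial point of that circle.
So each circuit of color $j$ runs once around a component of the preimage of an embedded circle.
Such a component is again an embedded circle, and it carries only one circuit.
\end{proof}

We fix such a graph $X$.
The next lemma says that in a suitable cover of $X$ the different passages of an edge can be placed independently of one another.

\begin{lemma}\label{orders}
Let $e^1,\dots,e^r$ be a list of edges of $X$, with repetitions allowed.
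For each circuit $C$ of $X$, choose a cyclic order on the pairs $(t,i)$ such that $e^t_i\in C$.
Then for every sufficiently large prime $N$ there are an $N$-sheeted cover $R$ of $X$ and distinct lifts of $e^1,\dots,e^r$ with the following property.
The preimage of each circuit $C$ is a single circuit of $R$, and the passages of the lifts lie on it in the chosen order.
\end{lemma}

\begin{proof}
For each $C$, choose disjoint open arcs $J_{t,i}\subset\mathbb R/\mathbb Z$ arranged in the given order.
Take $\varepsilon>0$ smaller than the lengths of all these arcs.
There is a number $K$ with the following property, for all $m\le\sum_j|w_j|$.
If none of the characters $z\mapsto\exp(2\pi\sqrt{-1}\,k\cdot z)$ with $0<\|k\|_\infty\le K$ is trivial on a finite subgroup $H\subset(\mathbb R/\mathbb Z)^m$, then each coset of $H$ meets each cube of side~$\varepsilon$.
Indeed, take a real trigonometric polynomial that has positive mean and is negative outside such a cube, and let $K$ bound its frequencies.
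Its average over a coset of $H$ equals its mean, so the coset meets the cube.
Translates of this polynomial serve for all the other cubes.

For an integer-valued function $\varphi$ on the edges of $X$, let $\varphi(C)$ be the sum of $\pm\varphi(e)$ along the circuit $C$, with the signs given by the direction of travel.
By Lemma~\ref{base}, the linear forms $\varphi\mapsto\varphi(C)$ are nonzero and pairwise nonproportional.
Their reciprocals have poles on different hyperplanes and hence are linearly independent.
So we can choose $\varphi$ such that all $\varphi(C)$ are nonzero and $\sum_C k_C/\varphi(C)\ne0$ for all integer vectors $(k_C)$ with $0<\|k\|_\infty\le K$.
For a large prime $N$, each $\varphi(C)$ has an inverse $u_C$ modulo $N$, and
\begin{equation}\label{generic}
\sum_C k_Cu_C\not\equiv0\pmod N\qquad\text{whenever } 0<\|k\|_\infty\le K.
\end{equation}

Let the vertices of $R$ be the pairs $(v,g)$, where $v$ is a vertex of $X$ and $g\in\mathbb Z/N$.
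An edge $e$ from $v$ to $v'$ has lifts $(e,g)$ from $(v,g)$ to $(v',g+\varphi(e))$.
One turn around $C$ adds $\varphi(C)$ to the second coordinate, so the preimage of $C$ is a single circuit.
Place its states in their cyclic order at equally spaced points of $\mathbb R/\mathbb Z$.
One turn around $C$ is then a shift by $1/N$.
Therefore, if $e_i\in C$, the passage $(e,g)_i$ is located at $gu_C/N$ plus a constant independent of~$g$.

By Lemma~\ref{base}, the passages $e_i$ of a given edge $e$ lie on distinct circuits~$C_i$.
As $g$ varies, the vector of locations of the passages of $(e,g)$ runs through a coset of the group generated by $(u_{C_i}/N)_i$.
By~\eqref{generic} this coset meets every cube of side~$\varepsilon$.
Hence each $e^t$ has a lift whose passages lie in the arcs $J_{t,i}$.
The lifts are distinct because the arcs are disjoint.
\end{proof}

\begin{lemma}\label{rewire}
Let $Z$ be a complete graph, possibly empty, and let $\Delta$ be a subgraph of $Z$ with $\kappa_j$ circuits of color~$j$.
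Suppose that $1\le k_j\le m_j$ and $k_j+\kappa_j\equiv|Z|+|X|\pmod2$ for all~$j$.
Then for every sufficiently large prime $N$ there is a complete graph $Z'\supset\Delta$ with $|Z|+N|X|$ vertices and an $a$-edge $f$ of $Z'$ outside $\Delta$ such that, for each $j$, exactly $k_j$ circuits of color $j$ are not contained in $\Delta$, and each of them runs along~$f$.
\end{lemma}

\begin{proof}
We obtain $Z'$ from $Z\sqcup R$ by switching disjoint pairs of edges, where $R$ is given by Lemma~\ref{orders}.
By~\eqref{switch}, the way in which the circuits are reconnected depends only on the cyclic orders of the passages involved.
So we may extend the list of edges step by step, insert the passages of each new edge anywhere on the circuits to which they belong, and choose $R$ at the end.
We regard the listed edges as edges of~$R$.

First list each edge of $X$ once, and let $f$ be one of these edges with label~$a$.
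For each edge $e$ of $Z$ outside $\Delta$, also list an edge $e'$ with the same label.
Order the passages of the listed edges arbitrarily and call them \emph{marks}.
Every circuit of $R$ contains a mark.
Now switch each $e$ with~$e'$.
A circuit that enters $R$ reaches a mark before it can leave, and a circuit that stays in $Z$ lies in~$\Delta$.
Thus every circuit not contained in $\Delta$ contains a mark.
Let $\rho_j$ be the first return map of $S$ on the marks of color~$j$.

We claim that four further switches multiply $\rho_j$ by any prescribed $3$-cycle, keep the other maps $\rho_k$ unchanged, and create no circuit without marks.
Let $A,B,D$ be distinct marks of color $j$, and fix a position $i$ of the letter $a$ in~$w_j$.
Every circuit of color $j$ goes through all positions of $w_j$.
So there are $a$-edges $\alpha,\beta,\delta$ of $X$ whose passages $\alpha_i,\beta_i,\delta_i$ lie on the circuits of $X$ under $A,B,D$, respectively.
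Add to the list four copies $p^1,p^2,p^3,p^4$ of~$\alpha$, two copies $q^1,q^3$ of~$\beta$, and two copies $q^2,q^4$ of~$\delta$.
Insert their passages of position $i$ immediately before the three marks, so as to form the following blocks of consecutive listed passages:
$$
p^1_i,\ p^2_i,\ p^3_i,\ p^4_i,\ A;\qquad q^1_i,\ q^3_i,\ B;\qquad q^2_i,\ q^4_i,\ D.
$$
For each other position $h$ of the letter $a$, of any color, insert
$$
p^1_h,\ p^3_h;\qquad q^1_h,\ q^3_h;\qquad p^2_h,\ p^4_h;\qquad q^2_h,\ q^4_h
$$
as four further blocks.
This is possible because the two passages in each block lie over the same state of~$X$.
All the blocks are placed apart from each other.
Now switch $p^t$ with $q^t$ for $t=1,2,3,4$.

For $h\ne i$, a trajectory arriving at $p^1_h$ goes on to $q^3_h$ and then continues as it previously did from~$p^3_h$.
The other three blocks of position $h$ behave in the same way.
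So these blocks only exchange segments containing no marks.
The trajectories entering the three blocks of position $i$ become
$$
p^1_i,\ q^3_i,\ p^4_i,\ D;\qquad q^1_i,\ p^2_i,\ q^4_i,\ A;\qquad q^2_i,\ p^3_i,\ B.
$$
They visit all the states of these blocks, so no circuit without marks appears.
The trajectories that used to reach $A,B,D$ now reach $D,A,B$, respectively.
This proves the claim.

The $3$-cycles generate the alternating group.
Hence, repeating this step, we can replace each $\rho_j$ by any permutation of the same sign, that is, by any permutation whose number of cycles has the same parity.
By~\eqref{parity}, for odd $N$ the number of cycles of $\rho_j$ is congruent to $|Z|+|X|-\kappa_j\equiv k_j$ modulo~$2$.
The edge $f$ has $m_j\ge k_j$ passages of color $j$, all of which are marks.
So we can replace $\rho_j$ by a permutation with exactly $k_j$ cycles, each containing a passage of~$f$.
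Neither $f$ nor any edge of $\Delta$ has been switched, and the lemma follows.
\end{proof}

We say that an $a$-edge of a complete graph is \emph{pure} if, for each $j$, all its passages of color $j$ lie on one circuit.

\begin{lemma}\label{lengthen}
Let $e$ be a pure edge of a complete graph.
For every sufficiently large even $M$, one can replace $e$ by a graph with $M$ new vertices so that the result is complete, each circuit running along $e$ is lengthened by $M$, and there are no other changes to the circuits.
Among the new edges there is a pure edge whose passages lie on the lengthened circuits.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{rewire} with $\Delta=\varnothing$ and $k_j=m_j$, taking for $Z$ a disjoint union of $t$ roses, where $t\equiv|X|\pmod 2$.
The parity condition holds because all $m_j$ are even.
Doing this for $t$ and $t+2$ with the same prime $N$, we obtain complete graphs with $M_0$ and $M_0+2$ vertices, where $M_0$ is even.
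Let $Y$ be either of them.
It has an $a$-edge $f$ such that every circuit of $Y$ contains exactly one passage of~$f$.

Add $Y$ to the given graph and switch $e$ with~$f$.
Each transposition in~\eqref{switch} joins a different circuit of $Y$ to the circuit of the same color running along~$e$.
The latter circuit thus absorbs all circuits of $Y$ of its color and is lengthened by~$|Y|$.
The two edges created by the switch are pure, with passages on the lengthened circuits, so the operation can be repeated.
It remains to note that every sufficiently large even number is a sum of terms equal to $M_0$ or $M_0+2$.
\end{proof}

\begin{theorem}\label{completion}
Let $\Delta$ be a graph in which the number of circuits of each color is congruent to $\kappa$ modulo~$2$.
Then for every sufficiently large $n\equiv\kappa+1\pmod2$ there is a complete graph with $n$ vertices that contains $\Delta$ and has exactly one circuit of each color not contained in~$\Delta$.
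Moreover, it has a pure edge whose passages lie on these circuits.
\end{theorem}

\begin{proof}
Complete $\Delta$ and, if necessary, add a rose to obtain a complete graph $Z$ with $|Z|+|X|\equiv\kappa+1\pmod 2$.
Apply Lemma~\ref{rewire} with all $k_j=1$.
The edge $f$ is not in $\Delta$, so it is pure.
Now apply Lemma~\ref{lengthen} to~$f$.
\end{proof}

We now drop the assumptions on the occurrences of letters.

\begin{theorem}\label{main}
The following assertions hold for words in $F_d$.
\begin{enumerate}
\item For every non-power $w$ there is a constant $C(w)$ such that, for all $n$, the set $w(A_n)$ contains each element of $A_n$ having a cycle of length at least $C(w)$.
In particular, it contains each element of order at least $C(w)!$.
\item Let $w_1,\dots,w_s$ be non-powers such that $w_j$ is not conjugate to $w_k^{\pm1}$ for $j\ne k$.
Then for every sufficiently large odd $n$ there are $g_1,\dots,g_d\in A_n$ such that all the permutations $w_j(g_1,\dots,g_d)$ are $n$-cycles.
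\end{enumerate}
\end{theorem}

\begin{proof}
The set $w(A_n)$ is invariant under conjugation by $S_n$, so only cycle types matter, and we may assume that the words are cyclically reduced.
Substitute $b_ka^2b_k$ for the $k$th generator of $F_d$, where $a,b_1,\dots,b_d$ are new letters.
No cancellation occurs, and the syllables $a^{\pm2}$ mark the original letters in the resulting cyclic words.
So the new words are again non-powers, pairwise nonconjugate up to inversion.
After unused letters are discarded, they satisfy all the earlier assumptions.
The permutation $b_ka^2b_k$ is even for all $a,b_k\in S_n$.
It is therefore enough to realize the required cycle types by the new words in complete graphs.
In particular, assertion~(2) is Theorem~\ref{completion} with $\Delta=\varnothing$.

To prove (1), let $s=1$ and denote the new word by~$w$.
A \emph{type} is a finite multiset of positive integers, called its parts.
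It is \emph{even} if it is the cycle type of an even permutation, and \emph{realizable} if it is the multiset of lengths of the circuits in a complete graph.
Realizable types are even, and a union of realizable types is realizable.
We need three supplies of such types.

(a) \emph{For each type $\lambda$ there is $L(\lambda)$ such that every even type $\lambda\cup\{\ell\}$ with $\ell\ge L(\lambda)$ is realizable.}
Let $\Delta_\lambda$ be the disjoint union of circles spelling $w^k$, one for each part $k$ of~$\lambda$.
Its circuits have type~$\lambda$.
Apply Theorem~\ref{completion} to $\Delta_\lambda$; the condition on $n$ there says precisely that the resulting type is even.

(b) \emph{For each type $\lambda$ there is $L'(\lambda)$ such that every even type $\lambda\cup\{\ell,\ell'\}$ with $\ell'$ even and $\ell,\ell'\ge L'(\lambda)$ is realizable.}
We first construct a graph $\Delta_0$ with a single circuit.
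Take an $a$-edge $e$ in the Cayley tree of the free group on our alphabet.
For each of the $m_1$ passages of $e$, take the path traced by its trajectory, extending $|w|$ edges beyond $e$ on both sides.
By~$(*)$, any two of these paths have fewer than $|w|$ common edges.
Hence their union is a tree in which their $2m_1$ endpoints are distinct leaves.
Order the paths cyclically, and join the end of each to the beginning of the next by a new arc with at least $|w|$ edges, labeled so that the periodic word $\cdots www\cdots$ is read without interruption.
In the resulting graph $\Delta_0$, the paths and arcs form one circuit, which contains all passages of~$e$.
Any circuit of $\Delta_0$ runs along a whole new arc, so by~$(*)$ there are no others.
Adding $|w|$ edges to one arc if necessary, we make the length $\ell'_0$ of this circuit even.

Theorem~\ref{completion} for $\Delta_\lambda\sqcup\Delta_0$ gives a complete graph of type $\lambda\cup\{\ell_0,\ell_0'\}$.
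It has a pure edge on the circuit of length $\ell_0$, and $e$ is a pure edge on the circuit of length~$\ell'_0$.
By Lemma~\ref{lengthen}, we can increase $\ell_0$ and $\ell_0'$ independently by any sufficiently large even numbers.
This proves~(b), since the evenness of $\lambda\cup\{\ell,\ell'\}$ forces $\ell\equiv\ell_0\pmod 2$.

(c) \emph{For each $k\ge1$ there is $N_k\ge1$ such that the type with $N_k$ parts, all equal to $k$, is realizable.}
Free groups are residually finite $p$-groups for every prime~$p$ \cite[6.1.9]{Rob96}.
So, given a prime power $p^t$, there is a finite $p$-quotient in which $w$ has order at least~$p^t$.
Factoring out the terms of a chief series one by one divides the order of $w$ by $1$ or $p$ at each step.
Hence $w$ has order exactly $p^t$ in some finite quotient.
Taking a product, we find a finite quotient in which $w$ has order~$k$.
Its Cayley graph has the required type.

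Now put $L_0=\max\{L(\varnothing),L'(\varnothing)\}$ and consider an even type with largest part~$\ell$.
Set this part aside.
From the other parts, remove the odd parts $\ge L_0$ one at a time, the even parts $\ge L_0$ in pairs, and the parts equal to $k<L_0$ in groups of~$N_k$, as long as possible.
By (a), (b), and (c), every removed group is realizable.
What remains is an even type of the form $\lambda\cup\{\ell\}$ or $\lambda\cup\{\ell,\ell'\}$.
Here $\ell'\le\ell$ is even, and $\lambda$ belongs to a finite set $\Lambda$ depending only on~$w$.

Let $L_1=\max_{\lambda\in\Lambda}L'(\lambda)$.
If $\ell'$ is present and $\ell'\ge L_1$, then the remaining type is realizable by~(b).
Otherwise it has the form $\mu\cup\{\ell\}$, where $\mu$ belongs to the finite set consisting of the types $\lambda$ and $\lambda\cup\{\ell'\}$ with $\lambda\in\Lambda$ and $\ell'<L_1$.
Let $C(w)\ge2$ be an integer exceeding all the corresponding numbers $L(\mu)$.
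Then for $\ell\ge C(w)$ the remaining type is realizable by~(a), and so is the original one.
Finally, a permutation whose cycles are all shorter than $C(w)$ has order less than $C(w)!$.
\end{proof}

Every nontrivial word can be written as $v^m$ with $v$ a non-power and $m\ge1$.
Denote by $P_m(n)$ the set of $m$th powers of elements of~$A_n$.

\begin{theorem}\label{count}
Let $w=v^m$, where $v$ is a non-power and $m\ge1$.
There is $c=c(w)>0$ such that, for all sufficiently large~$n$,
$$
(1-n^{-cn})\,|P_m(n)|\le|w(A_n)|\le|P_m(n)|.
$$
In particular, $|w(A_n)|/|A_n|\to1$ if $w$ is a non-power, and for every nontrivial word $w$ the ratio $n\,|w(A_n)|/|A_n|$ is bounded away from zero.
\end{theorem}

\begin{proof}
Clearly $w(A_n)\subset P_m(n)$.
Put $C=C(v)$.
If $\sigma=\tau^m$ with $\tau\in A_n$ and $\sigma$ has a cycle of length at least $C$, then so does~$\tau$.
By Theorem~\ref{main} we then have $\tau\in v(A_n)$, whence $\sigma\in w(A_n)$.
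Thus all cycles of an element of $P_m(n)\setminus w(A_n)$ are shorter than~$C$.

The proportion of such permutations in $S_n$ is the coefficient of $z^n$ in the series $\exp\bigl(\sum_{k<C}z^k/k\bigr)$.
All coefficients of this series are nonnegative, so substituting $z=n^{1/C}$ gives
$$
|P_m(n)\setminus w(A_n)|\le n!\,e^{Cn}\,n^{-n/C}.
$$
On the other hand, choose $\ell\equiv1\pmod{2m}$ with $n-2m<\ell\le n$.
Every $\ell$-cycle is even and is the $m$th power of one of its own powers.
Hence, for large~$n$,
$$
|P_m(n)|\ge\frac{n!}{\ell\,(n-\ell)!}\ge\frac{n!}{n\,(2m)!}.
$$
These two estimates give the required inequalities with $c=1/(2C)$, as well as the lower bound on $n\,|w(A_n)|/|A_n|$.
For $m=1$ we have $P_1(n)=A_n$.
\end{proof}

\end{document}
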